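# A single body cannot trap water waves in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness at every frequency in the two-dimensional linear water-wave problem with one fixed body of arbitrary shape. The body may be submerged or surface-piercing, in deep water or above an arbitrary bed that is flat at infinity. This removes the geometric conditions that have been needed since the 1950 theorems of John and Ursell. The same argument proves the conjecture that all two-dimensional sloshing eigenvalues are simple. Finally, a bed that approaches constant depth like $o(1/|x|)$ traps no wave, while one that does so like $O(1/|x|)$ can. This last example uses the shifted-symbol construction of Lőrinczi and Sasaki for relativistic Schrödinger operators.

## 1. Introduction

### 1.1 The problem

Let $\mathbb H=\{z=x+iy:\ y<0\}$. Water occupies a domain $W\subset\mathbb H$. Its free surface $\Gamma$ is an open subset of $\mathbb R$, and $W$ contains a half-disc about each point of $\Gamma$. The rest of $\partial W$ is rigid and fixed. The velocity potential of a time-harmonic motion satisfies

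$$\Delta\phi=0\ \text{ in }W,\qquad \phi_y=\nu\phi\ \text{ on }\Gamma,\qquad \partial_n\phi=0\ \text{ on }\partial W\setminus\Gamma, \tag{1}$$

where $\nu>0$ is the squared frequency divided by gravity. We may take $\phi$ real. A *trapped mode* is a nonzero solution of finite energy:

$$\int_W|\nabla\phi|^2+\int_\Gamma\phi^2<\infty .$$

In an open sea, trapped modes correspond to eigenvalues embedded in the continuous spectrum. They are the only obstruction to uniqueness in the radiation and diffraction problems, because the difference of two outgoing solutions has finite energy [KMV, §2.2.1].

We assume no smoothness of the rigid boundary, so we read (1) through the stream function. That is, $\phi$ is smooth on $W\cup\Gamma$ and has a harmonic conjugate $\psi$ that is continuous on $\overline W$ and constant on each component of $\partial W\setminus\Gamma$. For Lipschitz boundaries and thin plates, every weak solution of locally finite energy has this property, since its conjugate solves a Dirichlet problem with continuous data. We write $F=\phi+i\psi$.

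### 1.2 Previous results

**One surface-piercing body.** John [J] proved uniqueness when the body lies between the verticals through its two waterline points and the bed is flat outside them. Simon and Ursell [SU] replaced the verticals by lines at $45^\circ$, or slightly less in finite depth. Kuznetsov [K] allowed any contact angle, under a pointwise transversality condition on the contour. The recent scattering theory of Maity, Ocqueteau and Tucsnak [MOT] assumes that the contour is a graph.

**Submerged bodies.** Ursell [U] treated the circle, and Maz'ya [Ma] treated bodies satisfying a transversality condition. Motygin and P. McIver [MM] gave a criterion that must be checked for each geometry and frequency.

**Variable beds.** Uniqueness is known under restrictions on the bed or the frequency [VM, FG, M2].

**Two bodies.** M. McIver [M1] constructed a trapped mode for two surface-piercing bodies. For pairs of submerged bodies see [M3] and the computations in [Po].

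**Sloshing.** For a bounded container with one free-surface interval, all eigenvalues $\nu$ are conjectured to be simple. The fundamental eigenvalue is treated in [KKM]. For certain containers, the asymptotics in [LPPS] give simplicity of the large eigenvalues. Ghimenti, Micheletti and Pistoia [GMP] record the conjecture and prove generic simplicity.

To my knowledge, the general one-body problem, the general bed and the sloshing conjecture were all open.

### 1.3 New results

A *contour* is a connected finite union of compact Jordan arcs. We call $W$ a *one-body domain* if $\partial W$ is a disjoint union $\Gamma\cup S\cup B$ of the following kind.

The bed $B$ is one of two types.

- *Deep water.* $B=\emptyset$, and $W$ coincides with $\mathbb H$ outside a disc.
- *Finite depth.* Outside a disc, $W$ coincides with two half-strips $\{\pm x>0,\ -h_\pm<y<0\}$. The set $B\subset\mathbb H$ is a connected union of a contour and two horizontal rays.

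The wetted boundary $S$ of the body is one of three types.

- *Absent.* $S=\emptyset$ and $\Gamma=\mathbb R$.
- *Submerged.* $S\subset\mathbb H$ is a contour and $\Gamma=\mathbb R$.
- *Surface-piercing.* $\Gamma=\mathbb R\setminus[a_-,a_+]$ with $a_-\le a_+$, and $S$ is a contour containing $a_\pm$.

Overhangs, cusps, docks and thin plates are all allowed.

**Theorem 1.** *A one-body domain has no trapped mode, for any $\nu>0$.*

By [M1], the statement is false for two bodies.

**Theorem 2.** *Let $W$ be bounded, let $\Gamma=(a,b)$, and let $\partial W\setminus\Gamma$ be a contour. Suppose that at one end of $\Gamma$, say $a$, the domain contains a sector $\{a+re^{-i\theta}:0<r<r_0,\ 0<\theta<\theta_0\}$. Then every nonzero finite-energy solution of (1) has a finite nonzero limit at $a$ along $\Gamma$. Consequently every sloshing eigenvalue is simple.*

The sector condition holds for every Lipschitz container.

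**Theorem 3.** *Let $W$ be the region between $\Gamma=\mathbb R$ and a simple curve $B\subset\{-H\le y<0\}$ that runs from $x=-\infty$ to $x=+\infty$.*

*(a) If $y=-1+o(1/|x|)$ along at least one end of $B$, there is no trapped mode for any $\nu>0$.*

*(b) For every $\nu>0$ and every sufficiently small $\varepsilon>0$, there is a real-analytic bed $y=-d(x)$ with $|d(x)-1|\le C_\nu\,\varepsilon/(1+\varepsilon|x|)$ that has a trapped mode at $\nu$.*

We make no claim about three dimensions, oblique waves or freely floating bodies.

### 1.4 The method

Let $p=-i\,d/d\xi$. Lőrinczi and Sasaki [LS] control a non-local operator $\omega(p)$ by combining the formula $e^{-ik\xi}\omega(p)e^{ik\xi}=\omega(p+k)$ with an algebraic relation between the shifted symbols $\omega(p\pm k)$. The relation turns the troublesome non-local term into a local one.

In conformal coordinates, waves over a bed obey

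$$\omega(p)U_0=\nu JU_0,\qquad \omega(p)=p\tanh p,$$

where $U_0$ is the surface potential and $J$ is the derivative of the conformal map. With a real shift $k$, the construction of [LS] gives Theorem 3(b).

Our uniqueness argument formally resembles that construction. With the imaginary shift $k=i\pi/2$ there is another relation:

$$(p-\tfrac{i\pi}2)\,\omega(p+\tfrac{i\pi}2)=(p+\tfrac{i\pi}2)\,\omega(p-\tfrac{i\pi}2).$$

Formally it gives $\int e^{\pi\xi}U_0'\,\omega(p)U_0=0$, and hence the local identity $\int(e^{\pi\xi}J)'U_0^2=0$. The main observation is that $e^{\pi\xi}J$ is increasing for *every* bed, simply because the water lies below its surface. In the proofs we obtain the cancellation from Cauchy's theorem, a form that extends to bodies.

The resulting identities are of Rellich type. Such identities were used for water waves in [VM, Ma], and conformal maps were used in [FG, K]. Proposition 5 below is related to the Hamiltonian identity of [CS] and to its use with monotone potentials in [FLS]. Treating a streamline as a wall is borrowed from the inverse method of [M1].

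## 2. The conformal model

Suppose $W$ is simply connected, and let $z:\mathbb H\to W$ be a conformal map, with variable $s=\sigma+it$. All our boundaries are locally connected on the Riemann sphere, so $z$ extends continuously to the boundary by Carathéodory's theorem [P, Ch. 2].

Let $I$ be the preimage of $\Gamma$. We always arrange that $\infty\notin I$. The map $z$ extends by reflection across $I$, and $w:=z'>0$ on $I$. Put

$$u=\phi\circ z,\qquad f=\frac{d}{ds}F(z(s))=u_\sigma-iu_t .$$

The Dirichlet integral is conformally invariant, and $u_t=\nu wu$ on $I$. On an open interval that is mapped into the rigid boundary, $\psi$ is constant, so $f$ extends analytically and is real there.

If $u$ vanishes on an interval of $I$, then so does $f$, and hence $\phi\equiv0$.

**Lemma 4.** *On a component $(a,b)$ of $I$, with the convention $1/\infty=0$,*

$$-\frac{2}{s-a}\le\frac{w'(s)}{w(s)}\le\frac{2}{b-s}.$$

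*If $I=(0,\infty)$ and $W\ne\mathbb H$, then $w'<0$ on $I$.*

*Proof.* Since $z$ maps $\mathbb H$ into $\mathbb H$, it has a Herglotz representation

$$z(s)=\alpha s+\beta+\int_{\mathbb R}\Big(\frac1{\tau-s}-\frac{\tau}{1+\tau^2}\Big)d\mu(\tau),\qquad \alpha\ge0,\quad\beta\in\mathbb R,\quad\mu\ge0 .$$

Since $z$ is analytic and real on $I$, we have $\mu(I)=0$. Thus on $I$,

$$w(s)=\alpha+\int\frac{d\mu(\tau)}{(s-\tau)^2},\qquad w'(s)=\int\frac{-2}{s-\tau}\,\frac{d\mu(\tau)}{(s-\tau)^2}.$$

For $\tau\notin(a,b)$, the factor $-2/(s-\tau)$ lies between the stated bounds. If $I=(0,\infty)$ it is negative. Finally, $\mu=0$ would force $W=\mathbb H$. ∎

On $I$ we have $\operatorname{Im}f^2=-2u_\sigma u_t=-\nu w\,(u^2)'$. Hence, for $[c,d]\subset I$ and any smooth real function $Z$,

$$\operatorname{Im}\int_c^dZf^2\,ds=\nu\int_c^d(Zw)'u^2\,ds-\nu\big[Zwu^2\big]_c^d . \tag{2}$$

Let $C(e,r)$ denote the lower semicircle with centre $e\in\mathbb R$ and radius $r$, oriented from left to right. If $f\in L^2(\mathbb H)$, integration in polar coordinates gives

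$$\liminf_{r\to0}\ r\!\int_{C(e,r)}|f|^2|ds|=0,\qquad \liminf_{R\to\infty}\int_{C(0,R)}|f|^2|ds|=0 . \tag{3}$$

**Proposition 5.** *Let $W\neq\mathbb H$ and $I=(0,\infty)$, with $(-\infty,0)$ mapped into the rigid boundary. Suppose a solution of (1) satisfies the second relation in (3), and*

$$\liminf_{r\to0}\Big(\int_{C(0,r)}|f|^2|ds|+w(r)u(r)^2\Big)=0 . \tag{4}$$

*Then $\phi\equiv0$.*

*Proof.* Apply Cauchy's theorem to $f^2$ on $\{s\in\mathbb H:r<|s|<R\}$ and take imaginary parts. The negative axis contributes nothing. Using (2) with $Z=1$, and $w'<0$, we get

$$\nu\int_r^R|w'|u^2\,ds+\nu w(R)u(R)^2\le\nu w(r)u(r)^2+\int_{C(0,r)\cup C(0,R)}|f|^2|ds| .$$

The right side tends to zero along suitable sequences $r\to0$ and $R\to\infty$. Hence $u=0$ on $I$. ∎

## 3. Behaviour at infinity

The following asymptotics are classical. We include proofs because the exact form of the leading terms matters.

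**Lemma 6.** *In deep water, a finite-energy solution satisfies*

$$F'(z)=\frac{ic_0}{z^2}+O(|z|^{-3})\quad\text{as }z\to\infty,\qquad c_0\in\mathbb R .$$

*Moreover, $\phi=O(x^{-2})$ on $\Gamma$, and $\phi\to0$ at infinity.*

*Proof.* Put $v=F'$ and $G=v+i\nu F$. On $\Gamma$ we have $\operatorname{Im}G=-\phi_y+\nu\phi=0$. So $G$ extends by reflection to the exterior of a disc.

Since $v\in L^2(W)$, interior estimates give $|G'|=|v'+i\nu v|\le C\max(1,y^{-2})$ for large $|z|$. For real $x_0$ with $|x_0|$ large, apply the maximum principle to $((z-x_0)^2-4)^2G'(z)$ on the disc $|z-x_0|\le2$. On its boundary, $|(z-x_0)^2-4|=4|y|$. It follows that $G'$ is bounded near infinity.

Finite energy also gives $G'\to0$ along the negative imaginary axis. The Laurent series of $G'$ has real coefficients, and it has no $1/z$ term because $G$ is single-valued. Hence $G'=gz^{-2}+O(|z|^{-3})$ with $g$ real.

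Let $z\in\mathbb H$ be large, with $x\ge0$. Finite energy gives $v(z+T)\to0$ as $T\to+\infty$. Therefore

$$v(z)=-\int_0^\infty e^{i\nu T}G'(z+T)\,dT=\frac{G'(z)}{i\nu}+O(|z|^{-3}),$$

after two integrations by parts. For $x\le0$, integrate to the left instead. This proves the expansion, with $c_0=-g/\nu$.

On $\Gamma$ we have $\phi=\phi_y/\nu=O(x^{-2})$. Integrating $F'$ along large semicircles then gives $\phi\to0$. ∎

**Lemma 7.** *Suppose an end of $W$ is a half-strip of depth $h$, in which $\phi$ has finite energy. Then $|\phi|+|\nabla\phi|=O(e^{-\kappa_1|x|})$ there, with $\kappa_1>\pi/(2h)$. If this end corresponds to a finite point $b$ in a conformal model, then*

$$\lim_{r\to0}\int_{C(b,r)}|f|^2|ds|=0,\qquad \lim_{I\ni s\to b}w(s)u(s)^2=0 . \tag{5}$$

*Proof.* Consider $-d^2/dy^2$ on $(-h,0)$ with the boundary conditions of (1). Its eigenfunctions are $\cosh k(y+h)$ and $\cos\kappa_n(y+h)$, $n\ge1$, where

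$$k\tanh kh=\nu=-\kappa_n\tan\kappa_nh,\qquad (n-\tfrac12)\pi<\kappa_nh<n\pi .$$

Expand $\phi$ in this basis. Finite energy excludes the oscillating and growing terms, which gives the decay.

For definiteness take the right end. By Schwarz reflection, $s-b$ is a holomorphic function of $e^{-\pi z/h}$ near $0$, with a simple zero. So $r=|s-b|\asymp e^{-\pi x/h}$ and $|z'(s)|\asymp1/r$. Put $\gamma=\kappa_1h/\pi>\frac12$. Then $u=O(r^\gamma)$ and $f=O(r^{\gamma-1})$, so both quantities in (5) are $O(r^{2\gamma-1})$. ∎

## 4. Proof of Theorem 1

Let $\phi$ be a solution of finite energy.

### Step 1. No body

If $W=\mathbb H$, the Fourier transform of $\phi(\cdot,0)\in L^2$ is supported in $\{\pm\nu\}$, so $\phi=0$.

In finite depth, $W$ is simply connected. Choose the model with $I=(0,\infty)$, so that $s=0$ corresponds to the left end. By (3) and (5), Proposition 5 applies, and $\phi=0$.

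*Remark.* At the right end it would suffice that $\nabla\phi$ be bounded, since then $f=O(1/|s|)$. So such a bed never reflects a wave totally: its transmission coefficient has no zeros.

### Step 2. A surface-piercing body

Again $W$ is simply connected. In a disc model, the two halves of $\Gamma$ correspond to two open arcs. On one side they are separated by a nondegenerate arc mapped onto $S$. On the other side they are separated by a single point in deep water, and by the arc of the bed in finite depth.

**Choice of the map.** We first select a boundary point $Q$.

- In deep water, $Q$ is the point corresponding to infinity.
- In finite depth, $\phi$ is real-analytic on the open arc of the bed, and it tends to $0$ at both ends by Lemma 7. By Rolle's theorem its tangential derivative vanishes at some point of that arc. Take this point as $Q$.

Normalize the half-plane model so that $Q=\infty$ and $S$ corresponds to $[-1,1]$. Then

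$$I=(b_-,-1)\cup(1,b_+),$$

where $b_\pm=\pm\infty$ in deep water and $b_\pm$ are finite otherwise. In both cases

$$f(s)=\frac{ic}{s^2}+O(|s|^{-3})\quad\text{as }s\to\infty,\qquad c\in\mathbb R . \tag{6}$$

In deep water this follows from Lemma 6, because reflection at infinity gives $z=\alpha s+O(1)$ and $z'=\alpha+O(|s|^{-2})$ with $\alpha>0$. In finite depth, $F\circ z$ is holomorphic in $1/s$ near $0$, and its derivative there vanishes by the choice of $Q$. So (6) holds with $c=0$.

**The multiplier.** Let

$$Z(s)=\frac{(s^2-1)^2}{s},\qquad\text{so that}\qquad \frac{Z'}{Z}=\frac2{s-1}+\frac2{s+1}-\frac1s .$$

On $(1,b_+)$ we have $Z>0$, and Lemma 4 gives

$$\frac{(Zw)'}{Zw}\ge\frac2{s+1}-\frac1s=\frac{s-1}{s(s+1)}>0 .$$

On $(b_-,-1)$ we have $Z<0$, and Lemma 4 gives

$$\frac{(Zw)'}{Zw}\le\frac2{s-1}-\frac1s=\frac{s+1}{s(s-1)}<0 .$$

Therefore

$$(Zw)'>0\quad\text{on all of }I. \tag{7}$$

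**The identity.** Let $D$ be $\{s\in\mathbb H:|s|<R\}$ with small half-discs of radii $r_e$ removed about the points $e=0,\pm1$, and also about $e=b_\pm$ in finite depth. The function $Zf^2$ is holomorphic in $D$, continuous on $\overline D$, and real on the rigid intervals. Cauchy's theorem gives

$$\operatorname{Im}\int_{I\cap\partial D}Zf^2ds+\sum_e\operatorname{Im}\int_{C(e,r_e)}Zf^2ds=\operatorname{Im}\int_{C(0,R)}Zf^2ds . \tag{8}$$

Let $r_e\to0$ and $R\to\infty$. The semicircles behave as follows.

- By (6), $Zf^2=-c^2/s+O(|s|^{-2})$ at infinity. So the right side tends to $-\pi c^2$.
- Near $0$, $f$ is analytic and $f(0)$ is real. So the term $e=0$ tends to $\pi f(0)^2\ge0$.
- Since $Z(\pm1)=0$, the terms $e=\pm1$ tend to $0$ along suitable sequences, by (3).
- The terms $e=b_\pm$ tend to $0$, by (5).

Apply (2) to the first integral in (8). The two endpoint terms next to the body are

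$$\nu\,(Zwu^2)(1+r_1)\qquad\text{and}\qquad-\nu\,(Zwu^2)(-1-r_{-1}),$$

and both are nonnegative. The two outer endpoint terms tend to zero. In finite depth this follows from (5). In deep water they are $O(R^3\cdot R^{-4})$, by Lemma 6.

By (7) and monotone convergence, we obtain

$$\nu\int_I(Zw)'u^2\,ds+\pi f(0)^2+\pi c^2\le0 .$$

Hence $u=0$ on $I$, and $\phi\equiv0$.

### Step 3. A submerged body

Suppose $\phi\not\equiv0$. We cut $W$ along a streamline and reduce to the previous steps. Normalize $\psi=0$ on $S$.

The domain $W$ is doubly connected. It is the conformal image of an annulus $A$ whose inner circle $T$ corresponds to $S$, and the map extends continuously to $\overline A$. Regard $F$ as a function on $A$.

By reflection, $F$ extends holomorphically across $T$ and across the arc of the bed. It also extends across the arc of $\Gamma$, because it solves $F'+i\nu F=G$ in the variable $z$, and $G$ reflects across $\Gamma$. So $F$ is holomorphic near every point of $\overline A$, apart from the one or two points that correspond to infinity. At those points $\phi\to0$, by Lemmas 6 and 7.

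The function $\phi$ is not constant on $T$. Otherwise $F$ would be constant, and the surface condition would give $\phi=0$. After a change of sign we may therefore assume that

$$M=\max_T\phi>0 .$$

The set $K=\{\phi\ge M\}\subset\overline A$ is compact and avoids the points at infinity. Thus $F$ is holomorphic near $K$.

At a maximum point on $T$, choose a local conformal coordinate $q$ in which $T$ is the real axis, $A$ is the upper side, and $F=M-q^{2n}$ with $n\ge1$. On the ray $\arg q=\pi/(2n)$ we have $F=M+|q|^{2n}$. So there is a path $\ell$ that starts on $T$, enters $A$, and satisfies

$$F(\ell(\tau))=M+\tau .$$

Extend it within $A$ to a maximal path with this property, defined for $0\le\tau<\tau_*$. The path is injective. It stays in $K$, so $\tau_*<\infty$.

Its cluster set as $\tau\to\tau_*$ is connected and lies in the finite set $K\cap F^{-1}(M+\tau_*)$. Hence the path has an endpoint. The endpoint is not in $A$, because paths can be lifted locally through a nonconstant holomorphic map, even at a critical point. It is not on $T$, because $\phi\le M$ there. So it lies on the outer circle.

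The image of $\ell$ is therefore a Jordan arc $L$ from $S$ to a point $P\in\Gamma\cup B$, and $\psi=0$ on $L$. Thus $\phi$ is a trapped mode of the simply connected domain $W\setminus L$. There are two cases.

- If $P\in\Gamma$, this is a one-body domain with the surface-piercing contour $S\cup L$ and $a_-=a_+=P$. That contradicts Step 2.
- If $P\in B$, it is a domain with no body and with bed $B\cup L\cup S$, on which $\psi=0$. That contradicts Step 1. ∎

## 5. Proof of Theorem 2

The boundary of $W$ is connected, so $W$ is simply connected. Choose the model with $I=(0,\infty)$ and $z(0)=a$.

**A bound on $w$.** By reflection, $z$ maps $\mathbb C\setminus(-\infty,0]$ conformally onto the union of $W$, $\Gamma$ and the mirror image of $W$. For $s>0$, let $\delta(s)$ be the distance from $z(s)$ to the boundary of this union. Koebe's one-quarter theorem gives

$$\tfrac14sw(s)\le\delta(s)\le4sw(s).$$

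For small $s$, the sector condition gives $c_1(z(s)-a)\le\delta(s)\le z(s)-a$ with some $c_1\in(0,1]$. Put $\lambda=c_1/4$. Then $(\log(z-a))'\ge\lambda/s$, so $z(s)-a\le Cs^\lambda$. Hence

$$w(s)\le Cs^{\lambda-1}\qquad(0<s\le1). \tag{9}$$

**Continuity at $0$.** The function $u$ is in $H^1$ of the unit half-disc, so its trace lies in $L^q(0,1)$ for every finite $q$. By (9), the function $g=\nu wu$ lies in $L^{q_0}(0,1)$ for some $q_0>1$. Therefore

$$N(s)=-\frac1\pi\int_0^1g(\tau)\log|1-s/\tau|\,d\tau$$

is continuous, has locally finite Dirichlet integral, and satisfies $N(0)=0$.

As boundary values from $\mathbb H$, we have $N_t=g$ on $(0,1)$ and $N_t=0$ on $(-1,0)$. So $u-N$ extends by even reflection to a harmonic function in the punctured unit disc. It has finite energy, so the singularity is removable. In particular, $u$ is continuous at $0$.

**The value $u(0)$ is nonzero unless $\phi\equiv0$.** Suppose $u(0)=0$. Then $u=N+O(|s|)$ near $0$.

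Assume that $|u|\le C|s|^\beta$ on the unit half-disc. This is true for $\beta=0$. If $0<\beta'<1$ and $\beta'\le\beta+\lambda$, then (9) and scaling give

$$|N(s)|\le C\int_0^\infty\tau^{\beta'-1}\big|\log|1-s/\tau|\big|\,d\tau\le C'|s|^{\beta'} .$$

After finitely many such steps we reach $|u|\le C|s|^{3/4}$.

For small $r$, take a cutoff $0\le\chi\le1$ that equals $1$ on $r\le|s|\le2r$, is supported in $r/2<|s|<4r$, and has $|\nabla\chi|\le C/r$. Testing the equation with $\chi^2u$ gives

$$\int_{\mathbb H}|\nabla(\chi u)|^2=\int_{\mathbb H}|\nabla\chi|^2u^2+\nu\int_Iw\chi^2u^2\le Cr^{3/2}.$$

So $\int_{C(0,r')}|f|^2|ds|\le Cr^{1/2}$ for some $r'\in(r,2r)$. Also $w(r')u(r')^2\le Cr^{\lambda+1/2}$. Thus (4) holds, and Proposition 5 gives $\phi\equiv0$.

The linear functional $\phi\mapsto u(0)$ is therefore injective on each eigenspace. Each eigenspace is one-dimensional. ∎

## 6. Proof of Theorem 3

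We use the strip $\Sigma=\{\zeta=\xi+i\eta:-1<\eta<0\}$, mapped conformally onto $W$ so that the real line and the two ends are preserved. Write $J=dz/d\zeta$ and $U=\phi\circ z$. A subscript $0$ denotes the trace on $\eta=0$. The problem becomes

$$\Delta U=0,\qquad U_\eta=0\ \text{ on }\eta=-1,\qquad U_\eta=\nu JU\ \text{ on }\eta=0 . \tag{10}$$

### 6.1 Part (a)

By symmetry, assume that the hypothesis holds as $x\to-\infty$. Let $\phi$ have finite energy.

**The coefficient $J$.** On $W$, the function $\eta-y$ is bounded and harmonic. It vanishes on $\Gamma$ and is $o(1/|x|)$ on the left end of $B$. The maximum principle on $W\cap\{|x-x_0|<|x_0|/2\}$ gives

$$|\eta-y|\le o(1/|x_0|)+C\,\frac{\cosh((x-x_0)/H)\cos(y/H)}{\cosh(x_0/2H)}\qquad(x_0\to-\infty).$$

Odd reflection and the interior gradient estimate at $x_0$ give $\xi_x=\eta_y=1+o(1/|x_0|)$. Hence

$$V(\xi):=\nu(J(\xi)-1)=o(1/|\xi|)\qquad(\xi\to-\infty).$$

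In particular, $U\in H^1(\Sigma\cap\{\xi<0\})$.

**Exponential decay.** We use an Agmon-type weighted estimate. Given $\delta>0$, choose $L\ge1$ such that $|V|\le\delta/|\xi|$ for $\xi\le-L$. Put

$$\rho(\xi)=\chi(\xi)\exp\big(\tfrac\pi2\min(|\xi|,N)\big),$$

where $\chi$ is smooth and nonincreasing, equals $1$ for $\xi\le-L-1$, and vanishes for $\xi\ge-L$. Below, $C$ depends only on $\nu$, and $C_L$ is independent of $N$.

Let $e(\eta)$ be the normalized eigenfunction proportional to $\cosh k(\eta+1)$ from Lemma 7. Write $U=a(\xi)e(\eta)+P$ with $P(\xi,\cdot)\perp e$. By (10),

$$a''+k^2a=-e(0)VU_0 .$$

Near $-\infty$ we have $a\in H^1$ and $VU_0\in L^1$. Integrating the derivative of $e^{-ik\xi}(a'+ika)$ therefore gives

$$|a(\xi)|+|a'(\xi)|\le C\int_{-\infty}^\xi|VU_0| .$$

Since $\rho$ is nonincreasing, Hardy's inequality $\big\|\int_r^\infty v(\tau)\tau^{-1}d\tau\big\|_{L^2(0,\infty)}\le2\|v\|_{L^2(0,\infty)}$ yields

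$$\|\rho a\|_2+\|\rho a'\|_2\le C\delta\|\rho U_0\|_2 . \tag{11}$$

Next let $q(v)=\int_{-1}^0(v')^2d\eta-\nu v(0)^2$. On $e^\perp$ we have $q(v)\ge\kappa_1^2\|v\|^2$ with $\kappa_1>\pi/2$. We also have $q(v)\ge\frac12\|v'\|^2-C\|v\|^2$. Together these give

$$q(v)-\tfrac{\pi^2}4\|v\|^2\ge C^{-1}\|v\|_{H^1}^2\qquad(v\perp e).$$

Test (10) with $\rho^2P$. The cross terms with $ae$ vanish by orthogonality, leaving

$$\int\Big(\|\partial_\xi(\rho P)\|^2+q(\rho P)-(\rho')^2\|P\|^2\Big)d\xi=\int V\rho^2U_0P_0\,d\xi .$$

For $\xi<-L-1$ we have $|\rho'|\le\frac\pi2\rho$. With the trace inequality, this gives

$$\|\rho P\|_{H^1(\Sigma)}\le C\delta\|\rho U_0\|_2+C_L .$$

Adding (11), we obtain $\|\rho U\|_{H^1}\le C\delta\|\rho U\|_{H^1}+C_L$. Fix $\delta$ with $C\delta<\frac12$ and let $N\to\infty$. The result is

$$\int_{-\infty}^0e^{-\pi\xi}\Big(\int_{-1}^0|\nabla U|^2d\eta+U_0^2\Big)d\xi<\infty. \tag{12}$$

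Pass to the half-plane by $s=e^{\pi\zeta}$. At $r=e^{\pi\xi}$, the expression in (4) equals

$$\pi^{-1}e^{-\pi\xi}\Big(\int_{-1}^0|\nabla U|^2d\eta+JU_0^2\Big).$$

So (12) implies (4), and Proposition 5 gives $\phi\equiv0$. ∎

### 6.2 Part (b)

We follow [LS]: choose the eigenfunction first, in such a way that $\omega(p)U_0$ vanishes wherever $U_0$ does.

Let $\omega(p)=p\tanh p$, and choose $k>0$ with $\omega(k)=\nu$. Put $\omega_\pm(p)=\omega(p\pm k)$ and

$$m(p)=\frac{2\omega'(k)\,p}{\omega_+(p)-\omega_-(p)},\qquad n(p)=\frac{\omega_+(p)+\omega_-(p)}{2\nu}\,m(p).$$

The denominator of $m$ has a single real zero, which is simple and lies at $p=0$. It tends exponentially to $\pm2k$ as $p\to\pm\infty$. So $m$ and $n$ are smooth, real and even, and $m(0)=n(0)=1$. They and all their derivatives are $O(1+p^2)$.

Define

$$g(\xi)=2k\xi-\sin2k\xi,\qquad h=\frac1{1+\varepsilon^2g^2},\qquad U_0=\sin(k\xi)\,m(p)h .$$

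By construction, $(\omega_+-\omega_-)m(p)h=-2i\omega'(k)h'$. Therefore

$$\omega(p)U_0=\frac1{2i}\big(e^{ik\xi}\omega_+-e^{-ik\xi}\omega_-\big)m(p)h=\nu\sin(k\xi)\,n(p)h-\omega'(k)\cos(k\xi)\,h' .$$

Since $h'=-8k\varepsilon^2gh^2\sin^2k\xi$, this says that $\omega(p)U_0=\nu JU_0$, where

$$J=\frac{n(p)h+4k\nu^{-1}\omega'(k)\,\varepsilon^2gh^2\sin2k\xi}{m(p)h}. \tag{13}$$

It remains to show that $J$ is the derivative of a conformal map of the strip.

Put $\Lambda=1+\varepsilon|\xi|$. For $|\eta|\le3$ we have $g(\zeta)=2k\xi+O(1)$. So for small $\varepsilon$, the function $h$ is holomorphic there, with

$$|h|\asymp\Lambda^{-2},\qquad |\varepsilon^2gh^2|+|h'|\le C\varepsilon\Lambda^{-3}.$$

Cauchy's estimates then give $|h^{(j)}|\le C_j\varepsilon\Lambda^{-3}$ for all $j\ge1$ and $|\eta|\le2$.

The symbol $(m(p)-1)/(p(1+p^2)^2)$ is smooth, and it and all its derivatives are integrable. So it acts by convolution with a bounded, rapidly decreasing kernel. Applying this convolution to $p(1+p^2)^2h$ along horizontal lines extends $m(p)h-h$ holomorphically to $|\eta|<2$. The same holds with $n$ in place of $m$, and

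$$|m(p)h-h|+|n(p)h-h|\le C\varepsilon\Lambda^{-3}.$$

Thus, for small $\varepsilon$, the denominator in (13) has no zeros in $|\eta|<2$. The function $J$ is holomorphic there, is real on $\mathbb R$, and satisfies

$$|J-1|\le C\varepsilon/\Lambda<\tfrac12 .$$

Set $z(\zeta)=\int_0^\zeta J$. Since $\operatorname{Re}J>\frac12$ on a convex set, $z$ is univalent. It maps $\mathbb R$ onto $\mathbb R$. The function $X(\xi)=\operatorname{Re}z(\xi-i)$ has derivative in $(\frac12,\frac32)$. So $z(\Sigma)$ is the region between $\mathbb R$ and a real-analytic graph $y=-d(x)$, where

$$d(X(\xi))=\int_{-1}^0\operatorname{Re}J(\xi+i\eta)\,d\eta .$$

This gives $|d(x)-1|\le C\varepsilon/(1+\varepsilon|x|)$.

Finally, $U_0$ is real and nonzero, and it belongs to every Sobolev space $H^j(\mathbb R)$. The function

$$U=\frac{\cosh(p(\eta+1))}{\cosh p}\,U_0$$

solves (10) and has finite energy. Hence $U\circ z^{-1}$ is a trapped mode. ∎
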